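\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\def\ZZ{{\mathbb Z}}
\def\RR{{\mathbb R}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Einstein Constants and Smooth Topology\\ in Every Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
LeBrun and Li \cite{ll} recently found, in each of the dimensions $8,12,16,\ldots$, infinitely many closed manifolds that carry Einstein metrics of both signs. We prove that infinitely many such manifolds exist in {\em every} dimension $n\geq 4$, which is the optimal range. Our examples are moreover simply connected and spin. They are obtained by surgery on short closed curves, with the Riemannian Schwarzschild metric as the local model.
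\end{abstract}

\section{Introduction}

An {\em Einstein metric} is a Riemannian metric $g$ with
$$\Ric(g)=\lambda g$$
for a real number $\lambda$, its {\em Einstein constant}. In dimensions $2$ and $3$ such a metric has constant curvature, so the topology of a closed manifold determines the sign of $\lambda$. Besse \cite[p.~19]{bes} asked whether the sign is determined by the smooth manifold in general. The first counter-examples were found by Catanese and LeBrun \cite{cat}, and finitely many more in each of the same dimensions by R\u{a}sdeaconu and \c{S}uvaina \cite{rs}. The toric Einstein metrics of Li and Sun \cite{ls} then led to the following result \cite{ll}.

\begin{thm}[LeBrun--Li]\label{old}
If $n\geq 8$ is divisible by $4$, then infinitely many closed $n$-manifolds carry Einstein metrics of both signs. At least one closed spin $n$-manifold does so.
\end{thm}

All these examples are products of $4$-manifolds. The $\lambda<0$ factors are K\"ahler--Einstein surfaces, which are only $h$-cobordant to their $\lambda>0$ partners, so at least two factors are needed. We use a different source of Einstein metrics, and remove the restriction on the dimension altogether.

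\begin{main}\label{A}
For every $n\geq 4$, there are infinitely many closed simply connected spin $n$-manifolds, no two of them homotopy equivalent, each of which admits an Einstein metric with $\lambda=1$ and an Einstein metric with $\lambda=-1$.
\end{main}

By taking products, it suffices to treat dimensions $4$ to $7$. There the examples are explicit. We write $NM$ for the connected sum of $N$ copies of $M$, and set
$$W^n_N=(S^3\times S^{n-3})\,\#\,N(S^2\times S^{n-2}).$$

\begin{main}\label{B}
Each of the following manifolds, with its standard smooth structure, admits a $\lambda=1$ Einstein metric and infinitely many non-isometric $\lambda=-1$ Einstein metrics:\footnote{Case (a) contradicts Theorem 3 of the preprint \cite{sim}. That statement also asserts that orientable examples must be spin, so it already conflicts with \cite{cat}.}
\begin{itemize}
\item[(a)] $(2N^2-1)(S^2\times S^2)$, for odd $N\geq 1$;
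\item[(b)] $W^5_{2N}$, for $N\geq 3$;
\item[(c)] $W^6_{N}$, for $N\geq 3$;
\item[(d)] $W^7_{8N+2}$, for $N\geq 2$.
\end{itemize}
\end{main}

Our main tool, Theorem \ref{surgery}, produces Einstein metrics by surgery on very short circles. For $\lambda>0$ we apply it to products of lens spaces and spheres; in case (a), we instead quote the known toric metrics. For $\lambda<0$ we apply it to Dehn fillings of hyperbolic manifolds, and to twisted products of these.

Several ingredients are due to others. The filling metrics are those of Anderson \cite{and} and Bamler \cite{bam}. In dimension four we fill the link complement of Ivan\v{s}i\'c \cite{iv}, as Ratcliffe and Tschantz \cite{rt} did to obtain aspherical homology spheres, and we rely on Martelli's description \cite{mar} of the link. Schwarzschild surgery was used by Anderson \cite{and92} to construct almost Ricci-flat metrics, and Hintz \cite{hin} has glued small black holes along geodesics in Lorentzian signature. Schwarzschild and Kerr regions also occur in the recent four-dimensional constructions \cite{oz,diam,kerr}.

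\section{Schwarzschild Metrics}

Throughout, $\Delta=\nabla^*\nabla$, $\delta=-\dv$, $\delta^*\xi=\frac12\mathcal L_\xi g$, and $B=\delta+\frac12 d\tr$. On symmetric $2$-tensors we set $P=\nabla^*\nabla-2\mathring R$, with the sign convention $\mathring Rg=\Ric$. The linearized Ricci tensor is
$$\Ric'(h)=\tfrac12\Delta_Lh-\delta^*Bh .$$
For an Einstein metric, $\Delta_L=P+2\lambda$, and $\tr$ and $\delta$ intertwine $\Delta_L$ with the Hodge Laplacian \cite{bes}.

Let $p=n-2\geq2$. The Schwarzschild metric on $\RR^2\times S^p$ is the Ricci-flat metric
$$g_S=f\,dt^2+f^{-1}dr^2+r^2g_{S^p},\qquad f=1-r^{1-p},\quad r\geq1,$$
where $t$ has period $\beta=4\pi/(p-1)$. On $\{r>1\}$ we also use Cartesian coordinates $x\in\RR^{p+1}$, with $|x|=r$. Let $s$ be the distance to $\{r=1\}$, let a dot denote $d/ds$, and let $e_0,e_1$ be the unit vectors in the $t$ and $s$ directions. Put
$$\kappa_0=\dot f/2f,\qquad \kappa_1=\dot r/r,\qquad J=\sqrt f\,r^p,\qquad w=r^{-p-1}.$$
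Then $J\kappa_0=(p-1)/2$ and $\kappa_0\kappa_1=(p-1)w/2$. The sectional curvature is $p\kappa_0\kappa_1$ on $e_0\wedge e_1$, is $w$ on planes tangent to $S^p$, and is $-\kappa_0\kappa_1$ on mixed planes.

Let $\omega_j=x_j/r$. The function $u(r)\omega_j$ is harmonic if $(J\dot u)^{\textstyle\cdot}=pJu/r^2$. The solution that is regular and positive at $r=1$ is increasing, and can be normalized so that
\begin{equation}\label{u}
u=r-\frac{r^{2-p}}{2(p-1)}+O(r^{1-p}),
\end{equation}
with corresponding estimates for derivatives. The tensors
$$\psi_j=\nabla^2(u\omega_j)=O(r^{-p})$$
are trace-free, divergence-free, and annihilated by $P$. They represent translations. We will need the fact that
\begin{equation}\label{pos}
a_1:=\kappa_0\dot u>0\qquad\text{and}\qquad b_1:=\ddot u>0
\end{equation}
for all $s\geq0$. Both equal $pu/2$ at $s=0$. For $s>0$ the first inequality is clear, and the second follows from the identity $(Jr^2\ddot u)^{\textstyle\cdot}=J(1-f+r^2\kappa_0^2)\dot u$.

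The operator $P$ of $g_S$ has a negative eigenvalue, and its modes have been much studied \cite{gpy,gh,kod}. We give a direct proof of the statement we need.

\begin{prop}\label{kernel}
If $Ph=0$ and $|h|=O(r^{-\theta})$ for some $\theta>0$, then $h$ is a linear combination of the $\psi_j$.
\end{prop}

\begin{proof}
We have $\Delta|h|\leq Cw|h|$, and for $0<m<p-1$ the function $r^{-m}$ is a supersolution at large $r$. Thus $h=O(r^{-m})$ for all $m<p-1$. By interior estimates on the cover of the end which unwraps $t$, each derivative gains a power of $r$. The maximum principle now gives $\tr h=0$ and $\delta h=0$.

Let $\bar h$ be the average of $h$ under the action of $O(2)$ on $\RR^2$. The Euclidean Laplacians of its Cartesian components are $O(r^{-m-p-1})$. Hence $\bar h=Cr^{1-p}+O(r^{1/2-p})$ for a constant matrix $C$. The divergence and trace conditions force $C=0$, so
\begin{equation}\label{decay}
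\bar h=O(r^{1/2-p}).
\end{equation}

Set $a=\bar h(e_0,e_0)$ and $b=\bar h(e_1,e_1)$. These functions are analytic, are even in $s$, and agree at $s=0$. Let $D$ be the divergence, on the sphere of radius $r$, of the tangential part of $\bar h(e_1,\cdot)$. Using $\tr\bar h=0$, we find
\begin{align*}
(\Delta\bar h)_{00}&=\Delta a+2\kappa_0^2(a-b),\\
(\Delta\bar h)_{11}&=\Delta b-2\kappa_0^2(a-b)+2\kappa_1^2\big(a+(p+1)b\big)+4\kappa_1D,
\end{align*}
while $\delta\bar h=0$ gives
\begin{equation}\label{div}
\dot b+\kappa_0(b-a)+\kappa_1\big(a+(p+1)b\big)+D=0.
\end{equation}
Eliminating $D$ from $P\bar h=0$, we obtain the closed system
\begin{align}
\Delta a&=2(\kappa_0\kappa_1-\kappa_0^2)\,a+2\big(\kappa_0^2+(p+1)\kappa_0\kappa_1\big)\,b,\label{ea}\\
\Delta b-4\kappa_1\dot b&=2\big(\kappa_0^2+\kappa_1^2+(p-1)\kappa_0\kappa_1\big)\,a\nonumber\\
&\qquad+2\big((p+1)\kappa_1^2+3\kappa_0\kappa_1-\kappa_0^2\big)\,b.\label{eb}
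\end{align}
Its off-diagonal coefficients are positive. We claim that $a=b=0$ after a combination of the $\psi_j$ is subtracted from $h$. To prove this, replace $a$ and $b$ by their coefficients with respect to a spherical harmonic of degree $l$.

If $l=0$, then $D=0$, and \eqref{div} and \eqref{ea} say that $J(\dot a-2\kappa_0b)$ is constant. By \eqref{decay}, $\dot a=2\kappa_0b$. Since $\kappa_0\sim1/s$, it follows that $a(0)=b(0)=0$. A nonzero leading term $(a_*,b_*)s^m$ would have $m\geq2$, $ma_*=2b_*$, and $(m+1)b_*=a_*$. This is impossible.

If $l\geq1$, then \eqref{decay} and \eqref{ea} give $a=cr^{-p}+O(r^{-p-1/2})$, where $c=0$ unless $l=1$. By subtracting a combination of the $\psi_j$, we arrange that $c=0$ in that case too. Equation \eqref{eb} is now an Euler equation for $b$, with homogeneous solutions $r^{l-2}$ and $r^{-l-p-1}$ and with source $O(r^{-p-5/2})$. By \eqref{decay}, $b=O(r^{-p-1/2})$. On the other hand, the positive pair $(a_1,b_1)$ of \eqref{pos} is comparable to $r^{-p}$. It solves the system for $l=1$, and so is a supersolution for every $l\geq 1$.

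If $(a,b)\neq0$, then for a suitable sign and some $\tau>0$ the supersolution $(\hat a,\hat b)=\tau(a_1,b_1)\pm(a,b)$ is therefore non-negative, is positive near infinity, and has a component which vanishes somewhere. The strong maximum principle excludes a zero with $s>0$. Thus both components vanish at $s=0$, and $\hat a+\hat b\sim cs^m$ with $c>0$ and $m\geq2$. Add the two differential inequalities. The $\kappa_0^2$ terms cancel, leaving $-m^2cs^{m-2}\geq O(s^m)$. This contradiction proves the claim.

Now write $h=\phi\,\mathbf e+h'+h''$. Here $\mathbf e$ is the unit trace-free tensor which is a multiple of the metric on each factor of $\RR^2\times S^p$, the tensor $h'$ is the mixed part, and $h''$ is trace-free on each factor. This splitting is preserved by $\nabla_{e_0}$, $\nabla_{e_1}$ and $\mathring R$. The operator $2\mathring R$ equals $(p-1)(p+2)w$ on $\mathbf e$, equals $(p-1)w$ on $h'$, and is negative on $h''$. By the claim, $\phi$ has mean zero on each $t$-circle. Integrating by parts, we get
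\begin{equation}\label{form}
0\geq\int|\nabla_{e_0}h|^2+|\nabla_{e_1}h|^2-2\langle\mathring Rh,h\rangle .
\end{equation}
We show that each of the three components contributes positively unless it vanishes. For $h''$ this is clear. For the others we use Hardy's inequality $\int\dot\varphi^2\geq\int(\Delta v/v)\varphi^2$, where $v$ is any positive function of $r>1$. No boundary condition is needed at $\{r=1\}$, which has zero capacity.

For $v=r^{1-p}$ we have $\Delta v/v=(p-1)^2w$. So $h'$ contributes at least $\int|\nabla_{e_0}h'|^2$. This is positive unless $h'=0$, because the holonomy of a $t$-circle rotates the $(e_0,e_1)$-plane through the angle $2\pi r^{-p}$.

Finally, $\int|\nabla_{e_0}\phi|^2\geq\int(p-1)^2\phi^2/4f$. For $v=\sqrt f\,r^{-m}$,
$$\frac{\Delta v}{v}+\frac{(p-1)^2}{4f}=\frac{(p-1)^2(1-r^{-2p})}{4f}+\frac{m(p-1-m)}{r^2}+m(m+p-1)w .$$
The first term on the right is at least $p(p-1)w/2$. If $p\geq3$ and $m=p-1$, the total thus exceeds $(p-1)(p+2)w$. If $p=2$ and $m=3/2$, it exceeds $4w$ by $\frac14(1-\frac1r)(1+\frac2r)$. Hence \eqref{form} implies $h=0$.
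\end{proof}

The next lemma expresses the fact that accelerating a black hole requires a force. Fix a cut-off function $\chi(r)$ which is $0$ for $r\leq2$ and $1$ for $r\geq3$.

\begin{lem}\label{force}
Let $A=-2\langle \mathsf h,x\rangle dt^2+2\langle\Omega x,dx\rangle dt$, where $\mathsf h\in\RR^{p+1}$ and $\Omega$ is a skew matrix. Then
$$\int\langle\Ric'(\chi A),\psi_j\rangle=\tfrac12\,p\beta\vol(S^p)\,\mathsf h_j .$$
\end{lem}

\begin{proof}
The integral converges, since $\Ric'(\chi A)=O(r^{-p})$. The $\Omega$ term is odd under $t\mapsto-t$, and contributes nothing. By symmetry we may therefore take $A=-2x_jdt^2$. The integral is then the limit of the boundary integrals of
$$\tfrac12\langle A,\nabla_{e_1}\psi_j\rangle-\tfrac12\langle\nabla_{e_1}A,\psi_j\rangle-\psi_j(BA,e_1).$$
To leading order, $BA=-dx_j$, and \eqref{u} gives $\psi_j(e_0,e_0)=\frac{p-1}2r^{-p}\omega_j$ and $\psi_j(e_1,\cdot)=\frac12r^{-p}dx_j$. The integrand is thus asymptotic to $\frac12r^{-p}[(p^2-1)\omega_j^2+1]$. As $\omega_j^2$ has mean $1/(p+1)$, the formula follows.
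\end{proof}

\section{Einstein Surgery}

Fix $n\geq4$ and $\lambda=\pm1$. We consider a sequence of closed Riemannian $n$-manifolds $(M,g_0)$, with finite isometry groups $G$ and positive parameters $\eta\to0$. The index is suppressed, and the positive constants $c,C$ are independent of it. We write $a\asymp b$ if $cb\leq a\leq Cb$. We assume the following.

\begin{itemize}
\item[(S1)] There are $G$-invariant unions $\Gamma_u$ of a fixed number of disjoint embedded circles, with orthonormal normal frames, depending smoothly on a parameter $u$. Each circle has length $\asymp\eta^2$, and $\Gamma_u$ has normal injectivity radius at least $c\eta$. Along each circle, the frame consisting of the unit tangent and the normal frame has a constant connection matrix, of size $O(\eta^{-1})$. The group $G$ acts on the frames by constant matrices, independent of $u$.

\item[(S2)] Let $V$ be the space of $G$-invariant normal fields that are constant in these frames. The parameter $u$ ranges over the closed unit ball of $V$, and the geodesic curvature vector $H(u)\in V$ satisfies $\langle H(u),u\rangle\leq-c\eta^{-1}$ when $|u|=1$. If $\lambda=1$, then $V=0$.

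\item[(S3)] The curvature of $g_0$ and each of its derivatives are uniformly bounded. The tensor $\Ric(g_0)-\lambda g_0$ is $O(\eta)$ in $C^1$, and vanishes within distance $c$ of $\Gamma_u$. Each circle lies within distance $C\eta$ of a closed totally geodesic submanifold of codimension at least $2$ and normal injectivity radius at least $c$.

\item[(S4)] The operator $P_0$ of $g_0$ satisfies $\sup|h|\leq C\eta^{-1/10}\sup|P_0h|$ for all $G$-invariant $h$.
\end{itemize}

Let $M^\Gamma$ be the result of surgery on the framed circles $\Gamma=\Gamma_0$. Thus a neighborhood $S^1\times D^{n-1}$ of each circle is replaced by $D^2\times S^{n-2}$.

\begin{thm}\label{surgery}
For small $\eta$, the manifold $M^\Gamma$ admits an Einstein metric with Einstein constant $\lambda$. The maximum norm of its curvature tends to infinity as $\eta\to0$.
\end{thm}

\begin{proof}
All our constructions are $G$-equivariant and uniform in $u$.

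\medskip\noindent{\em Step 1: an approximate solution.}
Write the length of a circle of $\Gamma_u$ as $\beta\varepsilon$, so that $\varepsilon\asymp\eta^2$. In Fermi coordinates $(t,x)$ for $\varepsilon^{-2}g_0$, on the tube $r=|x|\leq c/\eta$, we have
$$\varepsilon^{-2}g_0=g_E+A+A_2,\qquad g_E=dt^2+|dx|^2 .$$
Here $A$ is as in Lemma \ref{force}, with $\mathsf h=\varepsilon H$ and $|\mathsf h|+|\Omega|=O(\eta)$, and $\partial^jA_2=O(\eta^2r^{2-j})$. Define $g$ to be $g_0$ outside the tubes, and set
$$\varepsilon^{-2}g=g_S+\chi\,(A+A_2)$$
for $r\leq c/2\eta$. For $r\geq3$ this equals $\varepsilon^{-2}g_0+(g_S-g_E)$, and we cut off the last summand in the region $c/2\eta\leq r\leq c/\eta$. This defines a metric on $M^\Gamma$.

Let $\rho$ be a weight comparable to $\min(1,\eta^2+\dist(\cdot,\Gamma_u))$, and so to $\varepsilon r$ on the inserted pieces. The $j$th derivative of the curvature of $g$ is $O(\rho^{-2-j})$. At each point, pull back by the exponential map to a ball of radius $c\rho$, and take the scale-invariant H\"older norms there. Let $\|h\|$ be the supremum of these $C^{2,\alpha}$ norms of $h$, and let $\|F\|_*$ be the supremum of the $C^{0,\alpha}$ norms of $\rho^2F$. The Schauder estimate
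\begin{equation}\label{sch}
\|h\|\leq C(\sup|h|+\|Ph\|_*)
\end{equation}
then holds uniformly, regardless of collapse.

Put $E=\Ric(g)-\lambda g$. In the rescaled tubes, $E$ comes from the interaction of $g_S-g_E=O(r^{-1})$ with $A+A_2=O(\eta r)$, from the cut-offs, and from a term of size $\varepsilon^2$. Each of these is $O(\eta r^{-2})$. Expanding about $g_S$ as well, we obtain
\begin{equation}\label{err}
\|E\|_*\leq C\eta,\qquad E=\Ric'_{g_S}(\chi A)+O(\eta^2)\quad\text{for }r\leq\eta^{-1/2},
\end{equation}
where the last error is measured by $g_S$.

\medskip\noindent{\em Step 2: the linear estimate.}
Fix a compactly supported $\zeta(r)\geq0$ with $\int\zeta\langle\psi_i,\psi_j\rangle=\delta_{ij}$. Call an invariant tensor $h$ {\em centered} if it is $L^2(g_S)$-orthogonal to every $\zeta\psi_j$ on every inserted piece. By invariance, this amounts to $\dim V$ conditions. We claim that, for small $\eta$,
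\begin{equation}\label{lin}
\|h\|\leq\eta^{-1/8}\|Ph\|_*\qquad\text{for all centered }h.
\end{equation}
Otherwise, along a subsequence, there are centered $h$ with $\|h\|=1$ and $\|Ph\|_*\leq\eta^{1/8}$. Regard $h_0=\chi h$ as a tensor on $M$. Then
$$|P_0h_0|\leq C(\eta^{1/8}+\eta^2/\rho)\rho^{-2}.$$

We use two barriers on $M$. Let $d$ be the distance to one of the submanifolds in (S3), and let $m=1/100$. Since the codimension is at least $2$, we have $-\Delta(\eta^2+d^2)^{m/2}\geq c(\eta^2+d^2)^{m/2-1}$ on a tube of fixed radius. Cut these functions off, and subtract their sum from a large constant. The maximum principle then gives
\begin{equation}\label{bar}
(\Delta+1)^{-1}(\eta+\rho)^{-2}\leq C\eta^{-1/100}.
\end{equation}
Next, let $b$ be the function $(1+r^2)^{-1/16}$ on the tubes about $\Gamma_u$, cut off where $r$ is a small multiple of $1/\eta$. Since $\Gamma_u$ has codimension at least $3$, we have $\Delta b\geq cb\rho^{-2}$ inside the cut-off radius, where also $b\geq c\eta^{1/8}$. The cut-off error is $O(\eta^{1/8-2})$. Hence
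$$|P_0h_0|\leq C(\Delta+1)b+C'\eta^{1/8}(\eta+\rho)^{-2},\qquad b\leq C\eta^{1/8}(\eta+\rho)^{-2}.$$

Write $P_0=(\Delta+1)-\mathcal K$, with $\mathcal K=1+2\mathring R$ bounded. Set $v=(\Delta+1)^{-1}P_0h_0$ and $v'=(\Delta+1)^{-1}\mathcal Kv$. Kato's inequality and \eqref{bar} give
$$|v|\leq Cb+C\eta^{0.115},\qquad|v'|\leq C\eta^{0.115}.$$
Since $P_0(h_0-v-v')=\mathcal Kv'$, condition (S4) yields
$$|h_0|\leq Cb+C\eta^{0.015}.$$
But $\sup|h|\geq c$ by \eqref{sch}, so this supremum is attained at bounded $r$ on some inserted piece. A subsequence therefore converges there to a nonzero solution of $Ph=0$ on $(\RR^2\times S^p,g_S)$, which is $O(r^{-1/8})$ and is orthogonal to the $\zeta\psi_j$. This contradicts Proposition \ref{kernel}, and proves \eqref{lin}.

\medskip\noindent{\em Step 3: solving the gauged equation.}
For $z\in V$, let $\Psi(z)$ be the tensor equal to $\sum z_j\zeta\psi_j$ on each inserted piece. For an invariant tensor $F$, let $[F]\in V$ have components $\int\langle F,\hat\chi\psi_j\rangle$, computed with $g_S$, where $\hat\chi=1-\chi(3\eta^{1/2}r)$. Then
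\begin{equation}\label{pair}
[\Psi(z)]=z,\qquad|[F]|\leq C\|F\|_*,\qquad|[Ph]|\leq C\eta^{1/2}\|h\|.
\end{equation}
For the last inequality, note that replacing $P$ by the Schwarzschild operator costs $O(\eta|\log\eta|)\|h\|$. We may then integrate by parts, and $P(\hat\chi\psi_j)=O(r^{-p-2})$ is supported where $r\asymp\eta^{-1/2}$.

The map $(h,z)\mapsto\frac12Ph-\Psi(z)$, with $h$ centered and with values in the invariant tensors, has index zero. By \eqref{lin} and \eqref{pair} it is invertible, and its inverse has norm $O(\eta^{-1/8})$. Consider the equation
\begin{equation}\label{gauged}
\Ric(g+h)-\lambda(g+h)+\delta^*_{g+h}B_gh=\Psi(z).
\end{equation}
Its left side is $E+\frac12Ph+Q(h)$, where $Q(0)=0$ and
$$\|Q(h)-Q(h')\|_*\leq C(\eta+\|h\|+\|h'\|)\|h-h'\|$$
for small $h,h'$. The contraction principle gives a solution with $\|h\|\leq C\eta^{7/8}$. It is smooth by elliptic regularity, and $z$ depends continuously on $u$. Apply $[\,\cdot\,]$ to \eqref{gauged}. By \eqref{err}, \eqref{pair} and Lemma \ref{force}, on each circle
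$$\varepsilon^{-1}z(u)=\tfrac12\,p\beta\vol(S^p)H(u)+O(\eta^{11/8-2}).$$
The error is $o(\eta^{-1})$. By (S2) and Brouwer's theorem, $z(u)=0$ for some $u$. We fix this $u$.

\medskip\noindent{\em Step 4: removing the gauge term.}
Let $\hat g=g+h$, $\xi=B_gh$, and $\hat E=\Ric(\hat g)-\lambda\hat g$, so that $\hat E=-\frac12\mathcal L_\xi\hat g$. Differentiate $\Ric(\hat g)-\lambda\hat g$ along the flow of $\xi$, and use the Bianchi identity $B_{\hat g}\hat E=0$. With respect to $\hat g$, this gives
\begin{equation}\label{sol}
(\Delta_L-2\lambda+\mathcal L_\xi)\hat E=0 .
\end{equation}
If $\lambda=1$, then $V=0$, so $\hat E$ is centered. By \eqref{sol}, $\|P\hat E\|_*\leq C\eta^{7/8}\|\hat E\|$, and \eqref{lin} forces $\hat E=0$.

If $\lambda=-1$, we use the usual argument for expanding solitons. The trace of \eqref{sol} says that $e=\tr\hat E$ satisfies $\Delta e+\xi(e)+2e=2|\hat E|^2$, so $e\geq0$ by the maximum principle. As $e$ is a divergence, $e=0$, and hence $\hat E=0$.

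Thus $\hat g$ is Einstein. On compact subsets of the inserted pieces, $\varepsilon^{-2}\hat g\to g_S$ in $C^2$, so the curvature of $\hat g$ is unbounded.
\end{proof}

\section{Positive Einstein Manifolds}

In dimension four we use a theorem of Li--Sun \cite{ls} and Ozuch \cite{oz}; see also \cite{bl,cs}.

\begin{thm}[Li--Sun, Ozuch]\label{toric}
For every $N\geq1$, the manifold $N(S^2\times S^2)$ admits a $\lambda=1$ Einstein metric.
\end{thm}

In higher dimensions we must first identify the results of our surgeries. From now on, each circle is an orbit of a free isometric circle action defined near it, and is given an invariant frame. A circle action on a connected spin manifold is {\em even} if it lifts to the spin structure, and {\em odd} otherwise. Parity is additive for commuting actions, and the rotation of a disk is odd. Consequently, a spin structure extends over a surgery, or over a Dehn filling, exactly when the circle being collapsed is odd.

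\begin{lem}\label{top}
Let $M$ be a closed spin $n$-manifold with finite $H_1$. Let $\Gamma$ consist of $N$ odd circles which normally generate $\pi_1(M)$. Then $M^\Gamma$ is diffeomorphic to $W^n_N$ in each of the following cases:
\begin{itemize}
\item $n=5$ and $H_2(M)=\ZZ$;
\item $n=6$, $H_2(M)=0$ and $H_3(M)=\ZZ^2$;
\item $n=7$ and $M=Y\times X$, where $Y$ is a rational homology $3$-sphere and $X$ is an integral homology $4$-sphere.
\end{itemize}
\end{lem}

\begin{proof}
The manifold $M^\Gamma$ is simply connected and spin. The trace $U$ of the surgery is obtained from $M$ by attaching $2$-handles, and from $M^\Gamma$ by attaching $(n-1)$-handles. Hence $H_2(M^\Gamma)=H_2(U)=H_2(M)\oplus\ZZ^N$. For $n=5$ we are done, since $H_2$ classifies simply connected spin $5$-manifolds \cite{sm5}.

For $n=6$ we also have $H_3(M^\Gamma)=H_3(U)=\ZZ^2$, so the homology is torsion-free. Since $H^4(U;\mathbb Q)=0$, the cubic form and $p_1$ of $M^\Gamma$ vanish. By Wall \cite{wall}, these invariants determine the diffeomorphism type.

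For $n=7$, the manifold $X$ bounds a smooth contractible manifold $Z$ by \cite{ker}. Attach the $2$-handles to $Y\times Z$. The result is a simply connected spin $8$-manifold with boundary $M^\Gamma$, whose only reduced homology is $H_2=\ZZ^N$ and $H_3=\ZZ$. By Smale \cite{sm}, it is built from a ball with $N$ $2$-handles and one $3$-handle. The $2$-handles are untwisted, by the spin condition. The attaching sphere of the $3$-handle is null-homologous, hence null-homotopic, hence unknotted, and its framing is unique because $\pi_2(SO(5))=0$. The boundary is therefore $W^7_N$.
\end{proof}

\begin{prop}\label{positive}
For $n=5,6,7$ and $N\geq3$, the manifold $W^n_N$ admits a $\lambda=1$ Einstein metric.
\end{prop}

\begin{proof}
Let $k$ be even, and let $\ZZ_k$ act on $S^3\subset\mathbb C^2$ by scalars. Give $M=(S^3/\ZZ_k)\times S^{n-3}$ the product metric with $\lambda=1$, and put $\eta=k^{-1/2}$. Let $\gamma$ be the Hopf circle $\{z_2=0\}/\ZZ_k$. Let $\Gamma$ be the product of $\gamma$ with the vertices of a regular $N$-gon in the unit circle of $\RR^2\subset\RR^2\times\RR^{n-4}$. Let $G$ be generated by $z_2\mapsto-z_2$, the dihedral group of the polygon, and $-1$ on $\RR^{n-4}$. Then $V=0$, and (S1)--(S3) hold.

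For (S4), lift to the fixed manifold $S^3\times S^{n-3}$. It suffices to show that $P_0$ has no $G$-invariant kernel there. It is positive on mixed tensors, and on tensors that are trace-free on each factor. On functions times the metric of one factor it acts as $\Delta-2$. The only eigenvalues of $\Delta$ on $S^m$ that are at most $2$ are $0$ and $m/(m-1)$. So a kernel occurs only for $n=5$, where it comes from the linear functions on $S^2$, and none of these is invariant.

Each circle generates $\pi_1(M)=\ZZ_k$. As $k$ is even, the Hopf action is odd for one of the two spin structures. Now apply Theorem \ref{surgery} and Lemma \ref{top}.
\end{proof}

\section{Hyperbolic Partners}

Fix an oriented finite-volume hyperbolic manifold of dimension $d=3$ or $4$, whose cusp sections are tori $\RR^{d-1}/\Lambda$. At each cusp, choose elements $\sigma_0,\tau$ of a basis of $\Lambda$, and consider the slope
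$$\sigma=\sigma_0+k\tau,\qquad k\to\infty .$$
Put $R=(d-1)|\sigma|/4\pi\asymp k$. The cusp metric can be written as $r^{-2}dr^2+r^2(d\theta^2+|dy|^2)$ for $0<r\leq R$, with $\sigma$ acting as translation by $4\pi/(d-1)$ in $\theta$. Following \cite{and,bam}, we replace it by
$$U^{-1}dr^2+U\,d\theta^2+r^2|dy|^2,\qquad U=r^2-\big(1-\chi(4r/R)\big)r^{3-d},\quad1\leq r\leq R .$$
This is a smooth metric on the Dehn filling along the slopes $\sigma$. Its curvature and all derivatives are uniformly bounded. It satisfies $\Ric=-(d-1)g$, except for an error $O(k^{1-d})$ supported where $r\asymp R$. A finite group of isometries that permutes the slopes $\pm\sigma$ acts on the filling, provided that the cusp sections are chosen invariantly.

The {\em core} $\{r=1\}$ is a totally geodesic flat $(d-2)$-torus, with normal injectivity radius tending to infinity. The circle $\RR\tau/\ZZ\tau$ acts freely and isometrically near it. Since $\tau=(\sigma-\sigma_0)/k$, its generator translates along the core with speed $\asymp k^{-2}$, and rotates the normal plane with speed $\asymp k^{-1}$. If $d=4$, the space of orbits in the core is a circle of length $\asymp k^{-1}$.

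We will use three kinds of building blocks:
\begin{itemize}
\item $X$, a filling as above with $d=4$;
\item $Y$, a filling with $d=3$, or a cover of one with diameter at most $2\log k+C$;
\item $\Sigma$, a closed hyperbolic surface with a finite group $K$ of orientation-preserving isometries, such that $\Sigma/K$ is a sphere with three cone points.
\end{itemize}
When applying Theorem \ref{surgery}, we rescale each block to have approximate Einstein constant $-1$, and we take $\eta=1/k$.

\begin{prop}\label{inverse}
On $X$, $Y\times Y$, $Y\times X$ and $Y\times\Sigma$, we have
$$\sup|h|\leq Ck^{1/10}\sup|Ph|$$
for large $k$. In the last case, $h$ is assumed to be $K$-invariant.
\end{prop}

\begin{proof}
We first estimate heat semigroups on the unscaled blocks, by Davies's method of exponential weights \cite{dav}. Let $L$ be $P$, or $\Delta$ on $1$-forms. Let $K$ be trivial for $X$ and $Y$. Suppose that an invariant, uniformly Lipschitz function $\varphi$ satisfies
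\begin{equation}\label{gap}
\int\langle Lh,h\rangle\geq\int(|\nabla\varphi|^2+c)|h|^2
\end{equation}
for all invariant $h$. Then $\|e^\varphi e^{-tL}h\|_{L^2}\leq e^{-ct}\|e^\varphi h\|_{L^2}$. The parabolic mean-value inequality \cite{sc} and volume doubling, which need no injectivity radius bound, give
\begin{equation}\label{heat}
|e^{-tL}h|(x)\leq Ce^{-ct}\,\Theta\sup|h|,\qquad\Theta^2=\frac{\int e^{2\varphi}}{e^{2\varphi(x)}\vol(K\cdot B_1(x))}.
\end{equation}
To verify \eqref{gap} we use Koiso's inequality \cite{koi}, which for our fillings reads
\begin{equation}\label{koiso}
\int\langle Ph,h\rangle\geq\int\big\langle(d-1-o(1)-\mathring R)h,h\big\rangle .
\end{equation}

On $Y$ the curvature is $-1+o(1)$. So $P\geq1-o(1)$ by \eqref{koiso}, and $\Delta\geq2-o(1)$ on $1$-forms by Bochner's formula. Take $\varphi=-0.999\dist(x,\cdot)$. By Bishop--Gromov, $\vol B_s(x)\leq Ce^{(2+o(1))s}\vol B_1(x)$. The diameter bound then gives $\Theta\leq Ck^{0.003}$.

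On $\Sigma$, an eigentensor of $\Delta_L$ with negative eigenvalue is trace-free and divergence-free. It is thus the real part of a holomorphic quadratic differential, and no nonzero such differential is $K$-invariant. So $P\geq2$ on invariant tensors. With $\varphi=-\dist(Kx,\cdot)$, volume comparison gives $\Theta\leq C$.

On $X$, the sectional curvatures of the coordinate planes in a filled cusp are $-1+r^{-3}$ (twice) and $-1-\frac12r^{-3}$ (four times), up to $o(1)$. The largest eigenvalue of $\mathring R$ is $1+2r^{-3}+o(1)$. Thus \eqref{koiso} gives
\begin{equation}\label{k4}
\int\langle Ph,h\rangle\geq\int\big(2-2r^{-3}-o(1)\big)|h|^2,
\end{equation}
where $r^{-3}$ is read as $0$ outside the filled cusps. Let $s$ be the distance to the cores. Near them $\dv\nabla s\geq1/s$, so integration by parts gives, for small $s_0$,
$$\int_{s<s_0}|h|^2\leq Cs_0\int(|\nabla h|^2+|h|^2)\leq Cs_0\int\big(\langle Ph,h\rangle+C|h|^2\big).$$
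For a small fixed $s_0$, this and \eqref{k4} imply $P\geq c_0>0$. Average this bound with \eqref{k4}, with weights $0.001$ and $0.999$. We obtain \eqref{gap} for
$$\varphi=-1.41\log\big(\max(r,10)/R\big),$$
extended by zero. The volume density is $\asymp r^2R^{-3}dr$, so $\int e^{2\varphi}\leq C$. Also $\vol B_1(x)\geq c(r/R)^3$ in the filled cusps, and $\vol B_1(x)\geq c$ elsewhere. Hence $\Theta\leq Ck^{0.09}$.

On a product, $P$ splits as $(P_1+\Delta_2)\oplus(\Delta_1+\Delta_2)\oplus(\Delta_1+P_2)$, where the middle summand acts on mixed tensors. The semigroups $e^{-t\Delta_i}$ do not increase sup norms. We apply \eqref{heat} to one factor in each summand, using $Y$ for the middle one, and integrate over $t\geq0$.
\end{proof}

This supplies (S4), also on quotients of these products. Condition (S3) will always hold with a core, or with the image of a core times the other factor. For (S1) and (S2) we use the following observation.

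\begin{lem}\label{move}
Let $M$ be $X$ or a quotient of one of the above products. Let $\Gamma$ be a $G$-invariant union of a fixed number of closed geodesics, with normal injectivity radius at least $c/k$. Suppose that these are orbits of local free circle actions, permuted up to sign by $G$. Suppose that each generator $Z$ translates along its geodesic with speed $\asymp k^{-2}$, and rotates one or two orthogonal normal planes with speed $\asymp k^{-1}$. If all elements of $V$ lie in the sum of these {\em twisting planes}, then {\rm(S1)} and {\rm(S2)} hold with $\eta=1/k$ and $\lambda=-1$.
\end{lem}

\begin{proof}
Let $\Gamma_u$ be the union of orbits $\exp(c_1\eta u)$, where $c_1$ is small and fixed. Parallel transport the frames radially. Then apply the smallest rotation that carries the transported tangent to $Z/|Z|$. The resulting frames are equivariant and $Z$-invariant. Their connection matrices are therefore constant, and of size $|\nabla Z|/|Z|=O(k)$. After rescaling lengths by $k$, the lifted orbits are close to Euclidean helices of small slope and bounded curvature. This proves (S1).

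At a displacement with components of length $s_i$ in the twisting planes,
$$|Z|^2=\Big(|Z|_\Gamma^2+\sum\vartheta_i^2s_i^2\Big)\big(1+O(|s|^2)\big),\qquad\vartheta_i\asymp k^{-1},$$
and this expansion may be differentiated. Since $H=-\nabla\log|Z|$, we get $\langle H(u),u\rangle\leq-ck$ for $|u|=1$.
\end{proof}

\section{Proofs of the Main Results}

The $\lambda=1$ metrics of Theorem \ref{B} are provided by Theorem \ref{toric} and Proposition \ref{positive}. We now construct the $\lambda=-1$ metrics, with $N$ fixed and $k\to\infty$. In each case the diffeomorphism type is independent of $k$, while the curvature is unbounded. So we automatically obtain infinitely many non-isometric metrics.

We start with dimensions five and six. Choose a hyperbolic knot with Alexander polynomial $1$, such as the Kinoshita--Terasaka knot. Let $\mu$ and $\ell$ be its meridian and longitude. Let $Y$ be the filling with slope $\ell+k\mu$, so that $\tau=\mu$. Its core $\gamma$ represents $\mu$, which normally generates $\pi_1(Y)$ and generates $H_1(Y)=\ZZ_k$.

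Let $\tilde Y$ be the associated $k$-fold cover. The preimage $\tilde\gamma$ of $\gamma$ is one circle, of length $\asymp1/k$, so $\tilde Y$ has diameter at most $2\log k+C$. Since the Alexander module vanishes, $H_1(\tilde Y\setminus\tilde\gamma)$ is generated by $k\mu$. Hence $\tilde Y$ is an integral homology sphere.

\begin{prop}\label{five}
For $N\geq3$, the manifold $W^5_{2N}$ admits $\lambda=-1$ Einstein metrics.
\end{prop}

\begin{proof}
Take $k$ odd. Let $\Sigma$ be the compact Riemann surface
$$w^k=\frac{z^N-1}{z^N+1},$$
with its hyperbolic metric. Let $K$ be generated by $w\mapsto e^{2\pi i/k}w$, $z\mapsto e^{2\pi i/N}z$, and $(z,w)\mapsto(1/z,-w)$. The quotient map $z^N+z^{-N}$ has three branch values. The first generator spans a central subgroup $\ZZ_k$, and has $2N$ fixed points $q_i$, about which it rotates by $\pm2\pi/k$. The quotient $\Sigma/\ZZ_k$ is the double of a regular $2N$-gon with angles $\pi/k$. So the $q_i$ are the centers of disjoint embedded disks of a fixed radius.

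Set $M=(\tilde Y\times\Sigma)/\ZZ_k$, using the diagonal action, and let $G=K$. Let $\Gamma$ be the union of the images of the $\tilde\gamma\times\{q_i\}$. The circle action near each combines the translation $\tau$ with rotation about $q_i$ at speed $\pm2\pi/k$. The twisting planes span the normal space. By Lemma \ref{move}, Proposition \ref{inverse} and Theorem \ref{surgery}, $M^\Gamma$ is Einstein for large $k$.

The quotient of $\pi_1(M)$ by $\pi_1(\tilde Y)$ is the genus-zero Fuchsian group $F$ of $\Sigma/\ZZ_k$. The circles map to generators of $F$. Each also normally generates the fundamental group of the copy of $Y$ that contains it. So they normally generate $\pi_1(M)$. Up to homotopy, $M$ fibers over the classifying space of $F$, with fiber the homology sphere $\tilde Y$. Hence $H_1(M)=H_1(F)$ is finite, and $H_2(M)=H_2(F)=\ZZ$.

Since $k$ is odd, $M$ is spin, and parities can be computed on $\tilde Y\times\Sigma$. In $\tilde Y$, the slope $\ell+k\mu$ is odd. So is $\ell$, which bounds a lifted Seifert surface. Thus $k\mu$ is even. The lifted action combines $k\mu$ with one full rotation about $q_i$, and is therefore odd. Lemma \ref{top} applies.
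\end{proof}

\begin{prop}\label{six}
For $N\geq3$, the manifold $W^6_N$ admits $\lambda=-1$ Einstein metrics.
\end{prop}

\begin{proof}
Take $k$ divisible by $2N$, and let $M=(\tilde Y\times\tilde Y)/\ZZ_k$, again using the diagonal action. The field $(\tau,\tau)$ generates a free circle action near the torus $(\tilde\gamma\times\tilde\gamma)/\ZZ_k$. The orbits in this torus form a circle of length $\asymp1/k$. Let $G$ be generated by the interchange of the factors and by $\ZZ_N\subset\ZZ_k$ acting on the first factor. It acts dihedrally on the circle of orbits. Let $\Gamma$ consist of the $N$ translates of the diagonal orbit. The stabilizer of each reverses its normal direction within the torus, so $V$ lies in the twisting planes. As before, $M^\Gamma$ is Einstein for large $k$.

Put $\pi=\pi_1(Y)$ and $\pi'=[\pi,\pi]=\pi_1(\tilde Y)$. Then $\pi_1(M)\subset\pi\times\pi$ is generated by $\pi'\times\pi'$ and the class $(\mu,\mu)$ of the diagonal orbit. Killing this class kills $([\mu,x],1)$ and $(1,[\mu,x])$ for all $x\in\pi'$. The normal closure in $\pi$ of these commutators is $\pi'$, because in the quotient the normal generator $\mu$ is central. So $(\mu,\mu)$ normally generates $\pi_1(M)$.

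The manifold $M$ is an oriented bundle over $Y$ with fiber $\tilde Y$. Therefore $H_1=\ZZ_k$, $H_2=0$ and $H_3=\ZZ^2$. It covers $Y\times Y$, and so is spin. Since $k$ is even and an orbit generates $H_1$, the circle action is odd for one of the two spin structures. Lemma \ref{top} applies.
\end{proof}

For dimensions four and seven we use Ivan\v{s}i\'c's link \cite{iv}. The following facts are contained in Theorem 1 of \cite{mar} and the accompanying description of the link. The coordinates of $\RR^5$ are indexed by $\ZZ_5$.

\begin{thm}[Ivan\v{s}i\'c, Martelli]\label{link}
There are five disjoint tori $T_j\subset S^4\cap\{x_j=0\}$ with the following properties.
\begin{itemize}
\item[(i)] Their complement is hyperbolic, of finite volume. The sign changes of the coordinates and the permutation $x_j\mapsto x_{-j}$ preserve it, and act on it isometrically.
\item[(ii)] Any two of the tori form a trivial link.
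\item[(iii)] The link group is generated by meridians $m_j$. A peripheral subgroup of $T_0$ is generated by $m_0$, $[m_2,m_3]$ and $[m_1^{-1},m_4^{-1}]$.
\item[(iv)] The torus $T_j$ divides the $3$-sphere $\{x_j=0\}$ into two solid tori, with cores $\{x_{j+i}=x_{j-i}=0\}$ for $i=1,2$. The $i$th solid torus meets the rest of the link in a chain of four circles, which runs once around it, and whose members belong alternately to $T_{j+i}$ and $T_{j-i}$.
\end{itemize}
\end{thm}

Let $\mu_j$ be the meridian of $T_j$. Let $\alpha_j$ and $\beta_j$ be the longitudes that bound meridian disks in the first and second solid tori, respectively. These three classes form a basis of the cusp lattice. They are reversed by changing the sign of $x_j$, of $x_{j\pm1}$, and of $x_{j\pm2}$, respectively, and each is fixed by the other sign changes. All three are odd for the spin structure of $S^4$, because their circle actions extend as rotations over neighborhoods of the disks they bound. The longitudes are null-homologous in the link complement, since each is reversed by two sign changes, whereas $x_i\mapsto-x_i$ reverses only the generator $m_i$ of $H_1$.

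Put $\tau_j=\alpha_j$ for $j=0,1,4$, and $\tau_j=\beta_j$ for $j=2,3$. By (iv), for $j\neq0$ the curve $\tau_j$ bounds a disk $D_j\subset\{x_j=0\}$ whose interior meets the link only in $T_0$. We will exploit these disks through the familiar relation between torus surgery and Gluck twists; compare \cite{iw}.

\begin{lem}\label{gluck}
Let $T^2\times D^2$ be embedded in a $4$-manifold, with meridian $\mu$, and let $\tau$ be a circle subgroup of $T^2$. Suppose that an orbit in the boundary bounds a disk in the exterior, and that the action extends over a neighborhood $D^2\times D^2$ of this disk by rotation of the first factor. Then, for even $k$, refilling with slope $\mu+k\tau$ does not change the diffeomorphism type.
\end{lem}

\begin{proof}
The orbit space of a neighborhood of the torus and the disk is a solid torus, whose boundary contains a disk of fixed points. The torus projects to its core $C$. Choose an arc $C'$ with endpoints in the fixed disk which, when closed up in that disk, is parallel to $C$. Its preimage is a $2$-sphere with neighborhood $S^2\times D^2$, on which the circle acts by rotating $S^2$.

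The annulus between $C$ and $C'$ defines a circle-valued function $\phi$ on the complement of $C\cup C'$. It equals $1$ away from the annulus, and has degree $\pm1$ on the meridians of $C$ and $C'$. For a suitable sign, $x\mapsto\phi(x)^{\pm k}\cdot x$ is a diffeomorphism of the exterior of the torus and the sphere that takes $\mu+k\tau$ to $\mu$. On $S^2\times S^1$ it is given by an even multiple of a loop in $SO(3)$, so it extends over $S^2\times D^2$.
\end{proof}

\begin{prop}\label{four}
For odd $N$, the manifold $(2N^2-1)(S^2\times S^2)$ admits $\lambda=-1$ Einstein metrics.
\end{prop}

\begin{proof}
Take the $\ZZ_N\times\ZZ_N$ cover of the link complement defined by $m_1\mapsto(1,0)$, $m_4\mapsto(0,1)$, and $m_0,m_2,m_3\mapsto0$. Let $\tilde\mu_j$ be $N\mu_j$ for $j=1,4$, and $\mu_j$ otherwise. For even $k$, let $X_N$ be the filling with slope $\tilde\mu_j+k\tau_j$ at every cusp over $T_j$. The involution
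$$\iota(x_0,x_1,x_2,x_3,x_4)=(-x_0,x_4,x_3,x_2,x_1)$$
acts as $-1$ on the cusp lattice of $T_0$. We orient the $\tau_j$ so that $\iota$ permutes the slopes up to sign. Let $G$ consist of all lifts of $1$ and $\iota$.

Each of the $N^2$ cores over $T_0$ is preserved by exactly one lift of $\iota$, which acts on it as a point reflection. Choose a $\tau_0$-orbit through a fixed point, and let $\Gamma$ consist of its $N^2$ translates. Then $V$ lies in the twisting planes, so $X_N^\Gamma$ is Einstein for large $k$. It is spin, because all the slopes and $\tau_0$ are odd.

To identify it, slide each circle of $\Gamma$, through orbits, to just outside its filling region. The surgery then provides a disk as in Lemma \ref{gluck}. So we may change the slopes over $T_0$ to $\mu_0$. After this, the lifts of the disks $D_j$ become available; by general position they miss the surgery circles. We use them to change the other slopes to $\tilde\mu_j$, one at a time. Thus $X_N^\Gamma$ is obtained from the $\ZZ_N\times\ZZ_N$ cover $Z$ of $S^4$ branched over $T_1\cup T_4$, by surgery on the $N^2$ lifts of $\alpha_0$.

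By (ii), $T_1$ and $T_4$ are unknotted and are separated by a $3$-sphere. The $N$-fold cyclic cover branched over an unknotted torus is $(N-1)(S^2\times S^2)$; see \cite{ak}. So $Z$ is a connected sum of $2N$ copies of this manifold, along the edges $e_{ij}$, $i,j\in\ZZ_N$, of a complete bipartite graph. That is,
$$Z=2N(N-1)(S^2\times S^2)\,\#\,(N-1)^2(S^1\times S^3).$$
In the free group $\pi_1(S^4\setminus(T_1\cup T_4))$, the classes $\mu_0$ and $\beta_0$ are trivial, by (iv). By (iii), $\alpha_0$ is therefore the commutator of a pair of free generators. Such a commutator is unique up to conjugacy and inversion, by Nielsen's theorem. So the lifts of $\alpha_0$ are homotopic to the $4$-cycles $e_{ij},e_{i+1,j},e_{i+1,j+1},e_{i,j+1}$.

Use the edges $e_{i0}$ and $e_{0j}$ as a maximal tree, and perform the surgeries with $0\leq i,j\leq N-2$ in lexicographic order. At each stage the circle is homotopic, and hence isotopic, to the core of the summand $S^1\times S^3$ belonging to $e_{i+1,j+1}$. The surgery removes that summand. The remaining $2N-1$ circles are then null-homotopic. Since the final manifold is spin, each of them contributes a summand $S^2\times S^2$. The total number of summands is $2N(N-1)+2N-1=2N^2-1$.
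\end{proof}

\begin{prop}\label{seven}
For $N\geq2$, the manifold $W^7_{8N+2}$ admits $\lambda=-1$ Einstein metrics.
\end{prop}

\begin{proof}
Let $k$ be even, and let $X=X_1$ be the filling just constructed. It has $H_1=0$ and Euler characteristic $2$, so it is an integral homology sphere. The preceding proof shows that a $\tau_0$-orbit is odd and normally generates $\pi_1(X)$.

The involution $\jmath(x)=(x_0,-x_1,-x_2,-x_3,-x_4)$ commutes with $\iota$. It reverses both $\mu_j$ and $\tau_j$ for $j\neq0$, and acts on the cusp of $T_0$ as translation by $(\alpha_0+\beta_0)/2$. So it acts on $X$. It carries our $\iota$-invariant orbit $C_1$ to a second orbit $C_2$, at distance $\asymp1/k$. The points $q_\pm=(\pm1,0,0,0,0)$ of the link complement are isolated fixed points of $\jmath$, and are interchanged by $\iota$.

In $\RR^3\subset S^3$, take a closed chain of $4N$ round circles, alternately horizontal and vertical, centered at the vertices of a regular polygon. We arrange that it is invariant under the group $\ZZ_2^2$ of half-turns about the coordinate axes. This group fixes the origin $o$, and fixes no nonzero tangent vector there. Chain links with at least five components are hyperbolic \cite{nr}, and the group may be assumed to act isometrically \cite{blp}. Let $Y$ be the result of $k$-surgery on every component. For large $k$ this is a rational homology sphere. Its cores $\gamma_1,\ldots,\gamma_{4N}$ are orbits of the meridian actions, and normally generate $\pi_1(Y)$. Since $k$ is even, the spin structure of $S^3$ induces one on $Y$, and the cores are odd for it. We choose all cusp neighborhoods to avoid $o$ and $q_\pm$.

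Now let $M=Y\times X$ and $G=\ZZ_2^2\times\langle\iota,\jmath\rangle$. Let $\Gamma$ consist of the $8N+2$ circles
$$\gamma_i\times\{q_\pm\},\qquad\{o\}\times C_1,\qquad\{o\}\times C_2 .$$
Along the circles $\gamma_i\times\{q_\pm\}$, the involution $\jmath$ reverses all directions tangent to $X$. Along the last two, $\ZZ_2^2$ fixes no direction tangent to $Y$, and $\iota$ reverses the normal direction within the core torus. So $V$ lies in the twisting planes, and $M^\Gamma$ is Einstein for large $k$. By Lemma \ref{top}, it is diffeomorphic to $W^7_{8N+2}$.
\end{proof}

Propositions \ref{five}, \ref{six}, \ref{four} and \ref{seven} complete the proof of Theorem \ref{B}.

\begin{proof}[Proof of Theorem \ref{A}]
Write $n=n_0+4m$ with $4\leq n_0\leq7$. Multiply the $n_0$-dimensional manifolds of Theorem \ref{B} by $m$ copies of a fixed manifold from case (a). The products are simply connected and spin, and carry product Einstein metrics with $\lambda=1$ and with $\lambda=-1$. Their second Betti numbers tend to infinity with $N$, so they represent infinitely many homotopy types.
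\end{proof}

One also obtains infinitely many non-spin examples in each dimension $n\geq8$. Indeed, multiply the $h$-cobordant pairs of non-spin Einstein $4$-manifolds from \cite{ll} by an $(n-4)$-manifold from Theorem \ref{A}, and apply the $h$-cobordism theorem. On the other hand, our method says nothing about $\lambda=0$. It would be interesting to know whether a single closed manifold can carry Einstein metrics with $\lambda=1$, $\lambda=0$ and $\lambda=-1$.

\end{document}
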